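# Fundamental theorems for Brauer categories with infinitesimal braids, and the exceptional series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lehrer and Zhang constructed a monoidal functor from the coloured Brauer category with infinitesimal braids to modules over a Lie superalgebra. We determine its image and kernel, with any number of poles, for every simple Lie algebra and for the natural module of every orthosymplectic Lie superalgebra. The description of the image fails for general simple Lie superalgebras. For the adjoint modules of the exceptional Lie algebras, relations with at most four boundary points generate the kernel. These relations are inconsistent for all but finitely many values of their parameter, which disproves Deligne's conjecture on the exceptional series.

## 1. Introduction and background

We describe the image of the diagrammatic functor of Lehrer and Zhang [LZ] and give generators for its kernel. For exceptional Lie algebras, the search for small generators leads to two old questions about the exceptional series, which we answer.

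### 1.1. Infinitesimal braids and the functor $\mathscr F$

Let $\mathfrak g$ be a finite dimensional complex Lie superalgebra with a non-degenerate even supersymmetric invariant form $(\,,\,)$. Put $\mathrm U=\mathrm U(\mathfrak g)$ and $t=\sum x_\alpha\otimes x^\alpha$, for dual bases of $\mathfrak g$. Fix finite sets of modules $\mathcal V\subset\mathcal M$. Each $L\in\mathcal V$ is finite dimensional and simple, and has a non-degenerate even supersymmetric invariant form. A symplectic module over a Lie algebra is therefore placed in odd degree.

The objects of the category $\mathcal{HB}$ of [LZ, Definition 2.8] are words in $\mathcal M$. Its diagrams consist of coloured arcs, *connectors* $\mathbb H(a,b)$ joining two arcs, and *coupons*. Arcs coloured by $\mathcal V$ are *thin* and may form cups and caps. The others are *poles*. Besides the Brauer relations, a connector is symmetric, changes sign when a thin arc through one of its ends is reversed, and obeys the four-term relation
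$$[\mathbb H_{12},\mathbb H_{13}+\mathbb H_{23}]=0 .$$
We allow finitely many coupons, all with thin legs. We write $X$ for the crossing and $E=\cup\circ\cap$.

The main theorem of [LZ], Theorem 2.19, constructs a monoidal functor $\mathscr F$ from $\mathcal{HB}$ to $\mathfrak g$-modules. It sends connectors to the action of $t$ and coupons to prescribed even homomorphisms. We use the following notation.

- $\mathcal{HB}^0$ is the subcategory without poles, $\mathscr F^0$ is the restriction of $\mathscr F$ to it, and $K^0=\ker\mathscr F^0$.
- $\Gamma$ is the product of the isometry (super)groups of the modules $L\in\mathcal V$.
- $N\subset\Gamma$ is the stabiliser of the images of the thin connectors and of the coupons.

### 1.2. Earlier work

The image and kernel of $\mathscr F^0$ are known for natural orthogonal, symplectic and orthosymplectic modules [LZ15, LZ17, DLZ, LZ21], and for the $7$-dimensional module of $G_2$ [Ku, BE]. The image is studied for strongly multiplicity free modules in [LZ06]. For orthogonal modules, our Theorem 3.1 also follows from Schrijver's theorem on tensor subalgebras [S1]. He used closed orbits to study closed diagrams in [S2, S3], and §3 uses the same idea.

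With one pole there is the basis theorem of Rui and Song [RS]. The paper [LZ] obtains the invariants of $\mathrm U(\mathfrak{osp})$ and treats projective Verma modules of $\mathfrak{sp}_2$. It asks whether the image contains the whole quantum family algebra.

The adjoint modules of the exceptional Lie algebras satisfy a common skein relation depending on one parameter [Cv, V]. Deligne [D1] conjectured that it has a semisimple model over the field of rational functions in that parameter. The resulting decomposition formulae were developed through the fourth tensor power in [CdM] and through the fifth in [W2]. A second question is whether the relation suffices to present the representation categories; see [MST]. Negative results for neighbouring families are due to Thurston [T] and Westbury [W1]. To our knowledge, both questions were open for the exceptional series itself.

### 1.3. Content of this paper

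**1.3.1.** For a simple Lie algebra, the image of $\mathscr F^0$ consists of all $N$-homomorphisms. If there are no coupons, $K^0$ is generated by one antisymmetriser for each thin colour and two relations among closed diagrams (Theorems 3.1 and 3.2).

**1.3.2.** Poles carrying the regular module $\mathrm U$ give all $N$-invariants in $\mathrm{Hom}(T,T')\otimes\mathrm U^{\otimes k}$. One pole requires no new relation, and several poles require one explicit relation for each pair (Theorem 4.1). Corollary 4.2 treats arbitrary Verma modules.

**1.3.3.** For $G_2,F_4,E_6,E_7,E_8$ the antisymmetriser is redundant. The four-point relations (5.1) present the representation category of $\mathrm{Aut}(\mathfrak g)$, and for a generic parameter they force $1=0$ (Theorem 5.2). For arbitrary thin colours, relations with at most eight boundary points suffice (Corollary 5.7).

**1.3.4.** Theorem 6.1 treats $\mathfrak{osp}(V)$ and answers the question in [LZ]. Theorem 6.2 shows that the description of the image is false for the adjoint module of $\mathfrak{osp}(2n+8|2n)$, $n\ge1$.

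Two points remain incomplete. One of the closed relations in Theorem 3.2 is not given by a formula, and Theorem 5.2 leaves finitely many rational parameters undecided.

## 2. Generic vectors in tensor categories

A *tensor category* is here an essentially small, additive, idempotent complete, $\mathbb C$-linear, rigid symmetric monoidal category. It need not be abelian. We write $\mathcal C^\natural$ for the additive idempotent completion of $\mathcal C$. An *extension* of $\mathcal C$ is a tensor category with a tensor functor from $\mathcal C$, not necessarily faithful.

A *vector* of an object $W$ is a morphism $\mathbf 1\to W$. We put $\underline W=\mathrm{Hom}(\mathbf 1,W)$. Formulae written with elements and dual bases stand for the corresponding morphisms, after polarisation if necessary.

Adjoining a *generic vector* $x$ of $W$ gives the extension $\mathcal C[x]$. Its morphisms $A\to B$ are polynomials in $x$, that is, elements of $\bigoplus_n\mathrm{Hom}(S^nW\otimes A,B)$. Equations are imposed by factoring out tensor ideals. In such a graded category, let $s\in\mathrm{End}(\mathbf 1)$ be homogeneous of positive degree and let $f$ have degree $0$. Then
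$$f\text{ vanishes after imposing }s=1\quad\Longrightarrow\quad s^nf=0\text{ for some }n. \tag{2.1}$$
Indeed, $f=(1-s)g$ forces $g=\sum s^nf$, and this sum must be finite.

### 2.1. Closed orbits

**Lemma 2.1.** *Let $\Gamma$ be a reductive group and $W,T$ finite dimensional $\Gamma$-modules. Let $w\in W$ have closed orbit and stabiliser $N$.*

1. *Evaluation at $w$ maps $(\mathbb C[W]\otimes T)^\Gamma$ onto $T^N$.*
2. *Let $\mathbf w$ be a vector of $W$ in an extension of $\mathrm{Rep}\,\Gamma$. Suppose $q_i(\mathbf w)=0$ for covariants $q_i\in(\mathbb C[W]\otimes T_i)^\Gamma$ whose coordinates generate the ideal of $\Gamma w$. Then $f(\mathbf w)=0$ for every covariant $f$ with $f(w)=0$.*

*Proof.* Taking invariants preserves the exactness of
$$\textstyle\bigoplus_i\mathbb C[W]\otimes T_i^*\otimes T\to\mathbb C[W]\otimes T\to\mathbb C[\Gamma/N]\otimes T\to0 .$$
This gives (1). It also shows that a covariant vanishing at $w$ is a sum of contractions of the $q_i$ with other covariants, which gives (2). ∎

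The lemma also holds when the symmetry of $\mathrm{Rep}\,\Gamma$ is twisted by a central parity element and $W$ is even.

### 2.2. Existentially closed extensions

The next construction is the existential closure of model theory, related to the Nullstellensatzian objects of [BSY, Ra]. Part (3) adapts a splitting argument of Deligne [D2, §2].

**Proposition 2.2.** *Let $Y\ne0$ be an object of a tensor category $\mathcal C$. There is an extension $\mathcal K$ in which $Y\neq0$, with the following properties.*

1. *If a finite system of polynomial equations in vectors has a solution in an extension of $\mathcal K$ in which $Y\ne0$, then it has a solution in $\mathcal K$. Systems without unknowns are allowed.*
2. *The ring $\Bbbk=\mathrm{End}(\mathbf 1)$ is an algebraically closed field, and every non-zero vector is a split monomorphism. In particular, $\underline W\times\underline{W^*}\to\Bbbk$ is non-degenerate.*
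3. *If $a=\dim_\Bbbk\underline W$ is finite, then $n=a-\dim W$ is a non-negative integer, and $W\cong\mathbf 1^a\oplus W'$ with $S^{n+1}W'=0$.*

*Proof.* Well-order the systems over $\mathcal C$. Run through them, adjoining a generic solution whenever this leaves $Y\ne0$, and taking direct limits at limit stages. Repeat with the resulting category, countably many times, and let $\mathcal K$ be the direct limit. The condition $\mathrm{id}_Y\ne0$ survives direct limits. Every system over $\mathcal K$ is defined at some stage, so (1) holds.

Let $z\ne0$ be a vector of $W$. By (1), $Y=0$ in $\mathcal K/\langle z\rangle$. Thus $\mathrm{id}_Y=g\circ(z\otimes\mathrm{id}_Y)$ for some $g$, and $z^{\otimes n}\otimes\mathrm{id}_Y\ne0$ for all $n$. By (2.1), adjoining a vector $w'$ of $W^*$ with $w'(z)=1$ leaves $Y\neq0$. So such a vector exists in $\mathcal K$. Taking $W=\mathbf 1$ shows that $\Bbbk$ is a field. It is algebraically closed because extension of scalars is faithful.

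For (3), part (2) gives $W=\mathbf 1^a\oplus W'$ with $\underline{W'}=0$. The equation $w'(w)=1$, for vectors of $W'$ and its dual, has no solution. By (1) and (2.1), $S^rW'\otimes Y=0$ for some $r$. Since $\mathbf 1$ is a summand of $Y\otimes Y^*$, we get $S^rW'=0$. Take $r$ minimal. The partial trace of the symmetriser gives $(\dim W'+r-1)\,\mathrm{id}_{S^{r-1}W'}=0$, so $n=r-1$. ∎

## 3. Diagrams without poles

In this section $\mathfrak g$ is a simple Lie algebra and $\mathcal V$ contains a non-trivial module $V$. Then $\mathfrak g\subset\mathfrak k:=\mathrm{Lie}\,\Gamma$. Let $G\subset\Gamma$ be the corresponding connected subgroup.

By Schur's lemma, $\mathfrak k^{\mathfrak g}=0$. An element of $\mathfrak k$ which annihilates $t\in S^2\mathfrak k$ normalises $\mathfrak g$, and hence lies in $\mathfrak g$. Thus $G$ is the identity component of $N$. If there are no coupons, $N$ is the normaliser of $G$.

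Let $\Sigma_L$ be the antisymmetriser on $\dim_{\mathbb C}L+1$ strands of colour $L$ if $L$ is even, and the symmetriser if $L$ is odd. The classical fundamental theorems [LZ15, Theorem 4.8] say that the Brauer category coloured by $\mathcal V$, modulo the $\Sigma_L$, has completion $\mathrm{Rep}\,\Gamma$.

So if $\mathcal Q$ is a quotient of $\mathcal{HB}^0$ in which all $\Sigma_L$ vanish, then $\mathcal Q^\natural$ is an extension of $\mathrm{Rep}\,\Gamma$. Bend the legs of the connectors upwards. By their symmetry and skew symmetry, they form a vector of $S^2\mathfrak k$. Together with the bent coupons they form a vector $\mathbf w$ of a $\Gamma$-module $W$. After bending, the morphisms of $\mathcal Q$ are exactly the values $f(\mathbf w)$ of covariants $f$. The functor $\mathscr F$ evaluates $f$ at a $G$-fixed point $w\in W$, whose stabiliser is $N$.

### 3.1. The image

**Theorem 3.1.** *The image of $\mathscr F^0$ consists of all $N$-homomorphisms between tensor products of modules in $\mathcal V$.*

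*Proof.* Choose a Hermitian product on $W$ invariant under a maximal compact subgroup of $\Gamma$ which contains a maximal compact subgroup of $G$. The functional $y\mapsto\langle yw,w\rangle$ on $\mathfrak k$ is $G$-invariant, so it is zero. Thus $w$ is a critical point of the norm on its orbit. By the Kempf–Ness theorem [KN] the orbit is closed, and Lemma 2.1(1) applies. ∎

### 3.2. The kernel

Let $\Theta=\cap\circ\mathbb H(V,V)\circ\cup$. Its value is minus the supertrace of the Casimir element on $V$, which is non-zero.

**Theorem 3.2.** *Suppose there are no coupons. Then $K^0$ is generated as a tensor ideal by the $\Sigma_L$, by $\Theta-\mathscr F(\Theta)$, and by one further linear combination of closed diagrams.*

*Proof.* Here $W=S^2\mathfrak k$ and $w=t$. Let $\theta$ be the invariant linear function on $W$ given by $\Theta$. Let $Z\subset W$ be the subscheme defined by the four-term relation and $\theta=\theta(t)$. A tangent vector $s$ to $Z$ at $t$ satisfies $\theta(s)=0$ and
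$$[s_{12},t_{13}+t_{23}]+[t_{12},s_{13}+s_{23}]=0 .$$
Contracting the third factor with $\phi\in\mathfrak k^*$ gives
$$t(\phi)\cdot s+s(\phi)\cdot t=0. \tag{3.1}$$
The elements $t(\phi)$ fill $\mathfrak g$, so $s$ is $\mathfrak g$-invariant modulo $\mathfrak k\cdot t$. By complete reducibility, we may subtract an element of $\mathfrak k\cdot t$ and assume that $s$ is invariant. Then (3.1) gives $s(\phi)\in\mathfrak g$ for all $\phi$. Hence $s\in(S^2\mathfrak g)^{\mathfrak g}=\mathbb Ct$, and $\theta(s)=0$ forces $s=0$.

Thus $Z$ and the smooth orbit $\Gamma t$ have the same tangent space, so the orbit is an open subscheme of $Z$. It is also closed. Its characteristic idempotent lifts to some $\epsilon\in\mathbb C[W]^\Gamma$, which is represented by closed diagrams. The equations of $Z$ and $\epsilon-1$ generate the ideal of the orbit. Now apply Lemma 2.1(2). ∎

## 4. Polar enhancements

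### 4.1. Reduction to the case without poles

Let $\mathfrak g\neq0$ be as in §1.1, and assume that some $V\in\mathcal V$ satisfies
$$\mathrm{str}_V(xy)=c\,(x,y)\quad(x,y\in\mathfrak g),\qquad c\ne0. \tag{4.1}$$
This holds in the setting of §3, and for the natural module of $\mathfrak{osp}(V)$.

Let $\mathbb L(a,b)$ consist of two vertical arcs coloured $a,b$ and a loop coloured $V$, with one connector from the loop to each arc. By (4.1),
$$R(a,b):=\mathbb L(a,b)-c\,\mathbb H(a,b)$$
lies in $\ker\mathscr F$. Let $\mathcal D$ be the completion of the image of $\mathscr F^0$.

**Theorem 4.1.** *Under assumption (4.1), $\mathfrak g$ is an object of $\mathcal D$, and the following hold.*

1. *Consider two words with the same $k$ poles, whose thin parts have images $T,T'$. Move the poles to the right by crossings. The image of $\mathscr F$ between these words is spanned by the colour preserving permutations of the poles, composed with the action of*
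$$\mathcal I=\bigoplus_{n_1,\dots,n_k}\mathrm{Hom}_{\mathcal D}(T,\,T'\otimes S^{n_1}\mathfrak g\otimes\dots\otimes S^{n_k}\mathfrak g)\subset\mathrm{Hom}_{\mathbb C}(T,T')\otimes\mathrm U^{\otimes k}.$$
*Here $S(\mathfrak g)$ is identified with $\mathrm U$ by symmetrisation. If the image of $\mathscr F^0$ consists of all $N$-homomorphisms, then $\mathcal I$ is the whole space of $N$-invariants.*
2. *If every pole carries the regular module $\mathrm U$, then $\ker\mathscr F$ is generated by $K^0$ and the $R(a,b)$.*
3. *Suppose $\mathfrak g$ is a simple Lie algebra, or $\mathfrak g=\mathfrak{osp}(V)$ and $\mathcal V=\{V\}$. Then in (2) one needs $R(a,b)$ only when both $a$ and $b$ are poles.*

*Proof.* Put $A_a=(\cap\otimes1)(1\otimes\mathbb H(V,a)):V\otimes V\otimes a\to a$. Its image under $\mathscr F$ is $y\otimes m\mapsto\pi(y)m$, where $\pi:V\otimes V\to\mathfrak g$ is defined by $(\pi(y),x)=\cap((1\otimes x)y)$. Put $j(x)=c^{-1}(1\otimes x)\cup$. Then $\pi j=1$ by (4.1), and $P=j\pi$ is $c^{-1}$ times a bent connector. So $\mathfrak g$ lies in $\mathcal D$, as do $\pi$, $j$, the actions on thin colours, the bracket and $t$.

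Let $\mathcal Q$ be the quotient of $\mathcal{HB}$ by $K^0$ and all $R(a,b)$. There is a monoidal functor $\mathcal D\to\mathcal Q^\natural$. In $\mathcal Q^\natural$ put $\rho_a=A_a(j\otimes1)$. Bending the thin leg of $R(V,a)=0$ gives
$$A_a=A_a(P\otimes1)=\rho_a(\pi\otimes1).$$
The loop $\mathbb L(a,b)$ is $A_a\otimes A_b$ applied to a nested double cup, and $\pi\otimes\pi$ maps this double cup to $c\,t$. Hence $R(a,b)=0$ gives
$$\mathbb H(a,b)=\textstyle\sum\rho_a(x_\alpha)\otimes\rho_b(x^\alpha). \tag{4.2}$$
The four-term relation on $(V,V,a)$ now reads
$$\textstyle\sum x_\alpha\otimes x_\beta\otimes\big([\rho_a(x^\alpha),\rho_a(x^\beta)]-\rho_a([x^\alpha,x^\beta])\big)=0,$$
where the first two factors act on $V$ and the usual sign rule is understood. Since $\mathfrak g\to\mathrm{End}\,V$ splits in $\mathcal D$, it follows that $\rho_a$ is a Lie algebra action.

By (4.2), every diagram is obtained in three steps. One applies a morphism $T\to T'\otimes\mathfrak g^{\otimes n_1}\otimes\dots\otimes\mathfrak g^{\otimes n_k}$ of $\mathcal D$, then lets the copies of $\mathfrak g$ act on the poles, and then permutes the poles. Interchanging adjacent copies of $\mathfrak g$ acting on one pole changes the result by a term with fewer copies. So symmetric tensors suffice, by induction. This proves (1).

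For (2), the Poincaré–Birkhoff–Witt theorem shows that $\mathcal I$ acts faithfully. Different permutations give independent summands. To see this, choose a non-zero even $x\in\mathfrak g$ and a PBW basis with $x$ last. Apply a given relation to $x^n\otimes x^{2n}\otimes\dots\otimes x^{kn}$ with $n$ large. The exponents of $x$ then separate the permutations.

For (3), work modulo $K^0$. If $\mathfrak g=\mathfrak{osp}(V)$ then $P=\frac12(1-X)$, so $R(V,a)=0$ is the skew symmetry of the connector.

Let $\mathfrak g$ be a simple Lie algebra. Bend the connectors from $a$ to the thin colours into a morphism $\mathbf e:a\to\mathfrak k\otimes a$. The four-term relations say that $(\varphi\otimes1)\mathbf e=0$, where $\varphi(y)=y\cdot t$ has kernel $\mathfrak g$. For thin $L$, the bent morphism $R(L,a)$ has the form $(f\otimes1)\mathbf e$, with $f$ in $\mathcal D$ independent of $a$. Since $\mathscr F(R(L,V))=0$, the map $f$ vanishes on $\mathfrak g$. As $N$ is reductive, $f=\psi\varphi$ for an $N$-homomorphism $\psi$. It lies in $\mathcal D$ by Theorem 3.1, so $R(L,a)=0$. ∎

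### 4.2. Verma modules

**Corollary 4.2.** *Let $\mathfrak g$ be a simple Lie algebra and $\mathcal V=\{V\}$, and suppose $N=G$. Let $M$ be any Verma module, with central character $\chi$. The full subcategory of $\mathfrak g$-modules with objects $M\otimes V^{\otimes r}$ is isomorphic to the one-pole category modulo $K^0$ and the relations $z=\chi(z)$, for $z$ central in $\mathrm U$.*

*Proof.* The ad-finite part of $\mathrm{End}_{\mathbb C}M$ is $\mathrm U/\mathrm{Ann}\,M$ by Joseph [J, Corollary 6.4], and $\mathrm{Ann}\,M=\mathrm U\ker\chi$ by Duflo [Di, 8.4.3]. Hence
$$\mathrm{Hom}_{\mathfrak g}(M\otimes T,M\otimes T')=(\mathrm{Hom}(T,T')\otimes\mathrm U/\mathrm U\ker\chi)^G .$$
By complete reducibility, this is $(\mathrm{Hom}(T,T')\otimes\mathrm U)^G$ modulo $\ker\chi$. Apply Theorems 3.1 and 4.1. ∎

This includes the natural module of every $\mathfrak{sp}_{2n}$. For $n=1$ it removes the projectivity hypothesis from the last theorem of [LZ, §7].

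## 5. Applications to the exceptional Lie algebras

### 5.1. The categories $\mathcal E(h)$

For $h\in\mathbb C\setminus\{-6\}$, put
$$b=\frac{h+6}3,\qquad d=\frac{2(h+1)(5h-6)}{h+6}.$$

**Definition 5.1.** A *Lie algebra of type $h$* in a tensor category is a Lie algebra object $\mathfrak g$ with a non-degenerate symmetric invariant form, such that
$$\dim\mathfrak g=d,\qquad\textstyle\sum\mathrm{ad}\,x_\alpha\,\mathrm{ad}\,x^\alpha=2h,\qquad(t-2)(t+b)(1+X)=2bE. \tag{5.1}$$
Here $t$ acts on $\mathfrak g\otimes\mathfrak g$. Let $\mathcal E(h)$ be the universal tensor category containing such an object.

Thus $\mathcal E(h)$ is the completion of a quotient of $\mathcal{HB}^0$, with one colour and one trivalent coupon representing the bracket. The relations are skew symmetry, the Jacobi identity, the expression of the connector through two coupons, and (5.1). Each has at most four boundary points.

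With long roots of squared length $2$, the algebras $G_2,D_4,F_4,E_6,E_7,E_8$ have type $h=4,6,9,12,18,30$ respectively [D1, V].

**Theorem 5.2.**

1. *Let $\mathfrak s$ be $G_2,F_4,E_6,E_7$ or $E_8$, and let $h$ be its type. Then $\mathscr F$ induces an equivalence $\mathcal E(h)\to\mathrm{Rep}\,\mathrm{Aut}(\mathfrak s)$.*
2. *If $\mathcal E(h)\ne0$, then $10(h+6)$ is an integer dividing $3600$. If moreover $h>3$, then $h\in\{4,6,9,12,18,30\}$.*

We shall adjoin an extremal $\mathfrak{sl}_2$ without losing any morphism, and then study the ordinary Lie algebra of vectors in an existentially closed extension. Throughout §§5.2–5.3 we assume
$$h\notin\tfrac1{10}\mathbb Z,\qquad\text{or}\qquad h\text{ is real, }h>3\text{ and }h\ne6. \tag{H}$$

### 5.2. Extremal vectors

Let $\mathfrak g$ be of type $h$ in $\mathcal C$. For a generic vector $e$, put $\gamma(y\otimes z)=(e,y)z$. For a $\mathfrak g$-valued polynomial $F$ in $e$, put
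$$TF=\textstyle\sum[x^\alpha,\partial_\alpha F],$$
where $\partial_\alpha$ is the derivation with $\partial_\alpha e=[e,x_\alpha]$. Invariance of the form, the Jacobi identity and the value of the Casimir give
$$T\gamma=\gamma t,\quad\gamma t(y\otimes z)=[[y,e],z],\quad Te=-2he,\quad T[e,y]=-h[e,y]. \tag{5.2}$$
For the last formula, note that $\sum x^\alpha\otimes[x_\alpha,e]$ is skew, so its product is half its commutator.

In particular, $\gamma t(y\otimes z-z\otimes y)=[[y,z],e]$, so $t^2=-ht$ on $\Lambda^2\mathfrak g$. Combining this with (5.1) gives
$$t^2=b(1+X+E)-\tfrac h3\,t(2-X). \tag{5.3}$$
Pairing (5.3) with $x^{\otimes4}$, we obtain
$$\mathrm{tr}(\mathrm{ad}\,x)^4=3b\,(x,x)^2. \tag{5.4}$$

Call a vector $e$ *extremal* if
$$[e,[e,y]]=-2(e,y)e$$
as an endomorphism of $\mathfrak g$. Equivalently, $(e,\gamma\rho)=0$ for $\rho\in I:=(t-2)S^2\mathfrak g$. Taking the trace gives $(e,e)=0$. Let $\mathcal C\{e\}$ be the graded extension obtained by adjoining a generic extremal vector. The $\partial_\alpha$ preserve the defining relation, so $T$ still acts.

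For a further generic vector $w$, put $s=(e,w)$ and $\xi=[e,w]$. Then $[\xi,e]=2se$, and
$$T(s^nF)=s^nTF-ns^{n-1}[\xi,F], \tag{5.5}$$
$$[\xi,[e,y]]=s[e,y]-(e,y)\xi-(\xi,y)e, \tag{5.6}$$
$$\gamma(t-2)(w\otimes z+z\otimes w)=-2[\xi,z]-2sz-2(e,z)w+[[z,w],e]. \tag{5.7}$$
To get (5.6), differentiate the extremal relation in the direction $\xi$ and add $[\mathrm{ad}\,\xi,\mathrm{ad}\,e]=2s\,\mathrm{ad}\,e$. Formula (5.7) follows from (5.2) and the Jacobi identity.

**Lemma 5.3.** *Let $F$ be a morphism of $\mathcal C\{e\}$ with target $\mathfrak g$, of degree $k\geq1$ in $e$. If $(e,F)=0$ and $TF=2kF$, then $F=0$.*

*Proof.* Put $J_0=0$. Let $J_i$ be generated by $J_{i-1}$ and the polarisations in $w$ of $s^{k-1}z$, under precomposition with morphisms of $\mathcal C$, where $z$ is as in the table. We claim that $T$ acts on $J_i/J_{i-1}$ by the stated scalar.

| $i$ | $z$ | scalar |
|---|---|---|
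| 1 | $e$ | $-2h-2k+2$ |
| 2 | $\xi$ | $-h$ |
| 3 | $[e,y]$ | $-h-k$ |
| 4 | $\gamma\rho,\ \rho\in I$ | $-b$ |
| 5 | $\gamma\rho,\ \rho\in\Lambda^2\mathfrak g$ | $k-1$ |

For $i\ne2$, the space $J_i$ contains all products of $z$ with scalar polynomials of degree $k-1$. The cases $i=1,2$ follow from (5.2) and (5.5).

For $i=3$, formula (5.6) gives
$$T(s^{k-1}[e,y])\equiv-(h+k-1)s^{k-1}[e,y]+(k-1)s^{k-2}(e,y)\xi\pmod{J_1}.$$
Polarising $s^{k-1}\xi$ shows that $s^{k-1}[e,y]+(k-1)s^{k-2}(e,y)\xi\in J_2$. The claim follows.

For $i=4$, relation (5.1) shows that $(T+b)z$ is a multiple of $e$. Applying the $\partial_\alpha$ to $(e,\gamma\rho)=0$ gives $[e,z]=0$, since $\rho$ is symmetric. So $[\xi,z]=[e,[w,z]]$, and the last term of (5.5) lies in $J_3$.

For $i=5$, we have $s^{k-1}Tz\in J_3$ and $(e,z)=0$. By (5.7), the last term of (5.5) is congruent to $(k-1)s^{k-1}z$ modulo $J_4$. This proves the claim.

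The scalar polynomials in $e$ form the quadratic algebra on $\mathfrak g$ with relations $\Lambda^2\mathfrak g+I$. Degree $k$ polynomials with values in $\mathfrak g$ form the quotient of $\mathfrak g^{\otimes(k+1)}$ by these relations in all adjacent positions except the last. Hence the kernel of $F\mapsto(e,F)$ comes from the relations in the last position, and lies in $J_5$. By (H), none of the five scalars equals $2k$. So $F=0$. ∎

**Lemma 5.4.** *Adjoining extremal vectors $e,u$ with $(e,u)=1$ is a faithful extension.*

*Proof.* Work in $\mathcal C\{e\}\{u\}$, with $s=(e,u)$ and $\xi=[e,u]$. Let $f$ be a morphism of $\mathcal C$. By (2.1), it suffices to show that $s^{k+1}f=0$ implies $s^kf=0$. For $k=0$ the hypothesis is $\mathrm{id}_{\mathfrak g}\otimes f=0$, and $d\neq0$.

Let $k\ge1$. Regard $s^ke\otimes f$ as a polynomial in $u$. It satisfies the hypotheses of Lemma 5.3, by (5.5). Hence
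$$s^ke\otimes f=0. \tag{5.8}$$

Now consider the following endomorphisms of $\mathfrak g$ as polynomials in $e$, omitting $\Psi_5$ if $k=1$:
$$\begin{aligned}\Psi_0y&=s^ky,&\Psi_1y&=s^{k-1}[e,[u,y]],&\Psi_2y&=s^{k-1}[u,[e,y]],\\ \Psi_3y&=s^{k-1}(u,y)e,&\Psi_4y&=s^{k-1}(e,y)u,&\Psi_5y&=s^{k-2}(\xi,y)\xi .\end{aligned}$$
From (5.6) and its analogue for $u$, for $k\geq2$,
$$\mathrm{ad}\,\xi\circ\Psi_1=s(\Psi_1+2\Psi_3-\Psi_5),\qquad\mathrm{ad}\,\xi\circ\Psi_2=-s(\Psi_2+2\Psi_4-\Psi_5).$$
Also $T[u,[e,y]]=\gamma t^2(y\otimes u)$, which is computed by (5.3), and
$$T((\xi,y)\xi)=-h(\xi,y)\xi+[\xi,[e,[u,y]]].$$
With (5.2) and (5.5), these formulae give
$$\begin{aligned}
T\Psi_0&=k(\Psi_2-\Psi_1),\\
T\Psi_1&=-h\Psi_1-(k-1)(\Psi_1+2\Psi_3-\Psi_5),\\
T\Psi_2&=b(\Psi_0+\Psi_3+\Psi_4)-\tfrac h3(\Psi_1+\Psi_2)+(k-1)(\Psi_2+2\Psi_4-\Psi_5),\\
T\Psi_3&=-(2h+2k-2)\Psi_3,\\
T\Psi_4&=\Psi_2+2(k-1)\Psi_4,\\
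T\Psi_5&=\Psi_1+2\Psi_3-(h+1)\Psi_5 .
\end{aligned}$$
Substitution shows that $T\Psi=2k\Psi$, where
$$\Psi=b\Psi_0-\frac{k(h+3)}{h+3k}\Psi_1+2k\Psi_2+\frac{k(h+3)(h+6k)}{3(h+3k)(h+2k-1)}\Psi_3+\frac{k(h+6k)}3\Psi_4-\frac{3k(k-1)}{h+3k}\Psi_5 .$$

Each $(e,\Psi_iy)$ is a numerical multiple of $s^k(e,y)$. So (5.8) and Lemma 5.3 give $\Psi\otimes f=0$. The traces of $\Psi_0,\dots,\Psi_5$ are $s^k$ times $d,2h,2h,1,1,2$. Therefore
$$\mathrm{tr}\,\Psi=\frac{(h+2k+1)(2h+3k)(5h+6k-6)(h+k-1)}{3(h+3k)(h+2k-1)}\,s^k .$$
The coefficient is non-zero by (H), so $s^kf=0$. ∎

These factors are the ones in the Landsberg–Manivel formula [LM] for the dimensions of Cartan powers.

### 5.3. The Lie algebra of vectors

We use the following result of Cohen, Steinbach, Ushirobira and Wales [CSUW, Theorem 4.1], which rests on the work of Zel'manov and Kostrikin on sandwich algebras:

*A Lie algebra $L$ over a field $\Bbbk$ of characteristic not $2$ is finite dimensional if it is generated by finitely many elements $x$ with $[x,[x,L]]\subset\Bbbk x$.*

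**Proposition 5.5.** *Let $\mathfrak g$ be of type $h$ in a category $\mathcal K$ as in Proposition 2.2, and assume (H). Then $h\in\{4,9,12,18,30\}$. Moreover, $\mathfrak g\cong\mathfrak s\otimes\mathbf 1$, where $\mathfrak s$ is the exceptional Lie algebra over $\Bbbk$ of type $h$.*

*Proof.* By Lemma 5.4, $\mathcal K$ contains extremal vectors $e,u$ with $(e,u)=1$. They generate a copy of $\mathfrak{sl}_2$ in the ordinary Lie algebra $\underline{\mathfrak g}$. Let $L\subset\underline{\mathfrak g}$ be generated by all extremal vectors. It is locally finite, by the quoted theorem. Call a finite dimensional simple subalgebra $\mathfrak s\subset L$ *admissible* if it contains $e$ and $u$.

*Step 1: decomposition.* Let $\mathfrak s$ be admissible. The kernel of $\mathrm U(\mathfrak s)\to\mathrm{End}(\mathfrak g)$ contains $e^3$. It therefore contains the cubes of all conjugates of $e$, and these conjugates span $\mathfrak s$. By PBW the kernel has finite codimension. So $\mathfrak g$ is a sum of objects $V_\mu\otimes U_\mu$, with $V_\mu$ a finite dimensional simple $\mathfrak s$-module.

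The image of $(\mathrm{ad}\,e)^2$ is $\Bbbk e$. Hence $[e,u]$ has eigenvalues in $\{0,\pm1,\pm2\}$, and its $2$-eigenobject is $\Bbbk e$. It follows that $[e,u]$ is the coroot of a long root, and
$$\mathfrak g=\mathfrak s\oplus Z\oplus\textstyle\bigoplus_{\langle\mu,\theta^\vee\rangle=1}V_\mu\otimes U_\mu . \tag{5.9}$$
Here $Z$ is the trivial isotypic part and $\theta$ is the highest root. By conjugacy, all long root vectors $e_\alpha$ of $\mathfrak s$ are extremal.

For a long root $\alpha$, let $\mathfrak g(\alpha)$ be the $1$-eigenobject of $\alpha^\vee$. For orthogonal long roots $\alpha,\beta$, let $\mathfrak g(\alpha,\beta)$ be the joint $(1,1)$-eigenobject. Define $\mathfrak s(\alpha)$ and $\mathfrak s(\alpha,\beta)$ similarly.

The Killing form gives $4h=8+2\dim\mathfrak g(\alpha)$. For commuting orthogonal $x,z$, polarising (5.4) gives
$$\mathrm{tr}\,(\mathrm{ad}\,x)^2(\mathrm{ad}\,z)^2=b\,(x,x)(z,z). \tag{5.10}$$
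Apply this to $\alpha^\vee,\beta^\vee$. The four eigenobjects $(\pm1,\pm1)$ are isomorphic, so
$$\dim\mathfrak g(\alpha)=2h-4,\qquad\dim\mathfrak g(\alpha,\beta)=b. \tag{5.11}$$
Likewise $\dim\mathfrak s(\alpha)=2h^\vee-4$, where $h^\vee$ is the dual Coxeter number of $\mathfrak s$.

*Step 2: enlargement.* Let $W$ be $\mathfrak g(\alpha)$ or $\mathfrak g(\alpha,\beta)$, and suppose $\dim_\Bbbk\underline W\ge n$. We claim that there is an admissible $\mathfrak s'\supset\mathfrak s$ with $\dim(\mathfrak s'\cap\underline W)\geq n$.

Let $y$ be a vector of $\alpha^\vee$-weight $\pm1$. Then $\mathrm{ad}\,y$ is nilpotent, and $\exp(\lambda\,\mathrm{ad}\,y)e_{\mp\alpha}$ is extremal for all $\lambda\in\Bbbk$. So $[y,e_{\mp\alpha}]\in L$, and applying $\mathrm{ad}\,e_{\pm\alpha}$ gives $y\in L$.

Choose $n$ independent vectors of $W$, and dual vectors of the opposite weight, using Proposition 2.2(2). Together with $\mathfrak s$ they generate a finite dimensional algebra $\mathfrak l\subset L$. Let $\mathfrak r$ be its radical, and choose a Levi subalgebra containing $\mathfrak s$. The $2$-eigenspace of $\alpha^\vee$ in $\mathfrak l$ is one dimensional. So $\mathfrak s$ lies in one simple ideal $\mathfrak s'$ of the Levi subalgebra and centralises the others.

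If $y\in\mathfrak r$ has weight $1$ and $y'\in\mathfrak l$ has weight $-1$, then $[y,[e_\alpha,y']]\in\mathfrak r\cap\Bbbk e_\alpha=0$. Pairing with $e_{-\alpha}$ gives $(y,y')=0$. Hence the components in $\mathfrak s'$ of the $n$ chosen vectors are independent. They lie in $\underline W$, which proves the claim.

*Step 3: classical types are excluded.* By (H), $b$ is not an integer $\le4$. So (5.11) and Proposition 2.2(3) give $\dim_\Bbbk\underline{\mathfrak g(\alpha,\beta)}\ge5$.

On the other hand, $\dim\mathfrak s(\alpha,\beta)$ is $2$ in type $A$ and $1$ in type $C$. For $\mathfrak{so}_m$, the long roots have the form $\pm\varepsilon_i\pm\varepsilon_j$. The dimension is then $4$ if $\alpha,\beta$ involve disjoint indices, and $m-4$ otherwise. Thus any three mutually orthogonal long roots of a classical algebra include a pair with $\dim\mathfrak s(\alpha,\beta)\le4$.

An admissible algebra of dimension greater than $248$ would be classical and would have three such roots. Enlarging it once for each pair would contradict the last assertion. So there is an admissible $\mathfrak s$ of maximal dimension. By Step 2,
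$$\mathfrak s(\alpha)=\underline{\mathfrak g(\alpha)},\qquad\dim\mathfrak s(\alpha,\beta)\ge5\ \text{ for all orthogonal long }\alpha,\beta .$$
By Proposition 2.2(3), $2h^\vee-2h$ is a non-negative integer. So the second alternative of (H) holds, and $h^\vee>3$. This excludes $A_1$ and $A_2$. Every other classical algebra has a pair with $\dim\mathfrak s(\alpha,\beta)\le4$. Hence $\mathfrak s$ is exceptional.

*Step 4: the remaining summands vanish.* The modules $V_\mu$ in (5.9) are as follows.

| $\mathfrak s$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $V_\mu$ | $7$ | $26$ | $27,\ 27^*$ | $56$ | none |
| multiplicity of the eigenvalue $1$ of $\alpha^\vee$ | $2$ | $6$ | $6,\ 6$ | $12$ | |

Since $\mathfrak s(\alpha)=\underline{\mathfrak g(\alpha)}$, we have $\underline{U_\mu}=0$. So $\dim U_\mu=-n$ and $S^{n+1}U_\mu=0$ for some integer $n\geq0$. For $E_6$ the two objects $U_\mu$ are dual, so they have the same $n$. By (5.11), $h$ equals
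$$4-n,\quad9-3n,\quad12-6n,\quad18-6n,\quad30$$
respectively. As $h>3$ and $h\ne6$, either all $U_\mu$ vanish, or $\mathfrak s=E_7$, $n=1$ and $h=12$.

In both cases $Z$ acts trivially on $V_\mu\otimes U_\mu$. Indeed, in the second case it acts on $U_\mu$ and preserves a non-degenerate form $\omega$. This form is alternating because $S^2U_\mu=0$. Then $\omega(zx,x')$ is symmetric in $x,x'$, so it is zero.

Hence $\mathrm{ad}\,x\,\mathrm{ad}\,z=0$ for $x\in\mathfrak s$ and $z\in Z$. By (5.10) the form vanishes on $Z$, so $Z=0$. In the second case we would get $\dim\mathfrak g=133-56=77$, whereas $d=78$. Therefore $\mathfrak g=\mathfrak s$ and $h=h^\vee$. ∎

### 5.4. Proof of Theorem 5.2

Suppose $\mathcal E(h)\ne0$, and apply Propositions 2.2 and 5.5 with $Y=\mathbf 1$. This gives $10h\in\mathbb Z$ and the last assertion of (2).

Multiplying the form by $-b/2$ replaces $t$ by $-2t/b$. This turns (5.1) into the same relations for $h'=-6h/(h+6)$. Hence $10h'\in\mathbb Z$ as well. Since $(h+6)(h'+6)=36$, part (2) follows.

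For (1), suppose $Y=\Lambda^{d+1}\mathfrak g$ is non-zero in $\mathcal E(h)$. Then it is non-zero in some $\mathcal K$, where $\mathfrak g\cong\mathbf 1^d$ by Proposition 5.5. This is absurd, so the antisymmetriser vanishes. Thus $\mathcal E(h)$ is an extension of $\mathrm{Rep}\,O_d$. Its morphisms are values of covariants at the coupon, which is a vector of $W=\Lambda^3\mathbb C^d$.

Let $Z\subset W$ be the subscheme defined by the Jacobi identity and (5.1), and let $w\in Z$ be the structure tensor of $\mathfrak s$. By Proposition 5.5, applied over vector spaces, every point of $Z$ is a Lie algebra isomorphic to $\mathfrak s$. Isomorphisms preserve Killing forms, so $Z$ is the orbit $O_d\,w$ as a set.

A tangent vector to $Z$ at $w$ is a $2$-cocycle. Since $H^2(\mathfrak s,\mathfrak s)=0$, it is induced by some $y\in\mathfrak{gl}_d$. The Killing form is fixed to first order, so $y\in\mathfrak{so}_d$. Therefore $Z$ is the reduced orbit, and its stabiliser is $\mathrm{Aut}(\mathfrak s)$.

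By Lemma 2.1 the functor is full and faithful. It is essentially surjective because $\mathfrak s$ is a faithful self-dual module over the reductive group $\mathrm{Aut}(\mathfrak s)$. ∎

### 5.5. Consequences

By Theorem 4.1(3), the same relations present the one-pole category with pole $\mathrm U(\mathfrak s)$.

**Corollary 5.6.** *Let $h$ be an indeterminate. No non-zero $\mathbb Q(h)$-linear rigid symmetric monoidal category contains a Lie algebra of type $h$. In particular, the interpolating category conjectured in [D1] does not exist.*

*Proof.* Extend scalars along an embedding $\mathbb Q(h)\to\mathbb C$ and apply Theorem 5.2(2). ∎

**Corollary 5.7.** *Let $\mathfrak g$ be exceptional, let $\mathcal V$ contain a non-trivial module $V$, and suppose there are no coupons. Then $K^0$ is generated by its elements with at most eight boundary points.*

*Proof.* Rescale the form as in §5.1, and let $\mathcal Q$ be the quotient of $\mathcal{HB}^0$ by these elements. The idempotent $P$ of §4.1 defines an object $\mathbf g\subset V\otimes V$ of $\mathcal Q^\natural$. It is a Lie algebra of type $h$, since each defining relation has at most eight $V$-legs.

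For $L\in\mathcal V$, the map $\mathrm U\to\mathrm{End}\,L\cong L\otimes L$ is surjective and $N$-equivariant. By Theorem 3.1, $L\otimes L$ is a summand in $\mathcal D$ of a sum of tensor powers of $\mathfrak g$. The relation expressing this has four boundary points, so it holds in $\mathcal Q^\natural$.

Suppose $Y=\mathrm{im}\,\Sigma_L\ne0$, and pass to $\mathcal K$. By Proposition 5.5, $L\otimes L$ is a sum of copies of $\mathbf 1$. If $\underline L\ne0$, then $L$ is a summand of $L\otimes L$, so $L\cong\mathbf 1^a$ with $a=\dim L$. If $\underline L=0$, then $\dim L=-n$ and $S^{n+1}L=0$. In both cases $Y=0$, a contradiction. Thus all $\Sigma_L$ vanish in $\mathcal Q$, and Theorem 3.2 completes the proof. ∎

## 6. Applications to Lie superalgebras

### 6.1. The natural orthosymplectic module

Let $\mathfrak g=\mathfrak{osp}(V)$ and $\mathcal V=\{V\}$, with no coupons. Normalise the form so that $t$ acts on $V\otimes V$ as $X-E$. Then (4.1) holds with $c=2$.

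Imposing $\mathbb H(V,V)=X-E$ gives the multi-polar Brauer category of [LZ, §3.2]. Its part without poles is the Brauer category. The Brauer functor $\mathcal F$ is full onto $\mathrm{OSp}(V)$-homomorphisms [LZ17, DLZ], and its kernel is described in [LZ21]. Theorem 4.1 therefore gives the following result.

**Theorem 6.1.** *The functor $\mathcal F_{\mathrm U}$ of [LZ, §6] maps the morphisms $r\to s$ of the polar Brauer category onto*
$$(\mathrm U\otimes\mathrm{Hom}_{\mathbb C}(V^{\otimes r},V^{\otimes s}))^{\mathrm{OSp}(V)}.$$
*Its kernel is generated by $\ker\mathcal F$. With several poles, the only additional generator is $\mathbb L(m,m)-2\mathbb H(m,m)$, where $m$ is the pole colour.*

The case $r=s=1$ answers the question in [LZ, Remark 6.4] affirmatively.

### 6.2. An obstruction from triality

Let $V_n=\mathbb C^{2n+8|2n}$ and $\mathfrak g_n=\mathfrak{osp}(V_n)=\Lambda^2V_n$. Define a functional on $\mathfrak g_n^{\otimes4}$ by $q_n=\mathrm{str}_{V_n}(x_1x_2x_3x_4)$.

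**Theorem 6.2.** *Let $n\ge1$ and $\mathcal V=\{\mathfrak g_n\}$, with no coupons. Then $q_n$ is $N$-invariant but is not in the image of $\mathscr F^0$. Hence this image is not the category of homomorphisms of any subgroup of $\Gamma$.*

*Proof.* The group $N$ normalises $\mathrm{ad}\,\mathfrak g_n$. The Killing form is non-degenerate, so all derivations are inner. By Schur's lemma, $\mathrm{Lie}\,N=\mathrm{ad}\,\mathfrak g_n$, and every complex point of $N$ is an automorphism up to sign.

Every automorphism comes from $O_{2n+8}\times Sp_{2n}$. This holds on the even part because $2n+8>8$, and an automorphism trivial on the even part is $\pm1$ on the odd part. So $q_n$ is $N$-invariant.

Suppose $q_n=\mathscr F^0(D)$. Double the arcs of $D$ and expand each connector using $t=X-E$ on $V_n\otimes V_n$. This gives a morphism $D'$ of the Brauer category with parameter $8$. It evaluates to the value of $D$ on $\mathfrak g_m$ for every $m\geq0$. Similarly, one Brauer morphism $q$ represents all the $q_m$.

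Since $q-D'$ vanishes on $V_n$, its pairing with every Brauer diagram is zero. The Brauer functor for $O_8$ is full and $O_8$ is reductive, so $q-D'$ vanishes on $V_0$. Thus $q_0$ is the value of $D$ on $\mathfrak{so}_8$, and is invariant under triality.

But for $x$ dual to $\varepsilon_1$, the trace of $x^4$ is $2$ on the vector module and $\frac12$ on a half-spin module. This is a contradiction. Finally, any subgroup fixing the image lies in $N$, and so fixes $q_n$. ∎

**Remark 6.3.** The same algebras explain the exclusion of $h=6$. The Brauer functor for $O_8$ is injective on morphisms with at most sixteen boundary points [LZ15, Theorem 4.8]. So (5.1) holds for $\Lambda^2$ in the Brauer category with parameter $8$, and every $\mathfrak g_n$ has type $6$. Since $\Lambda^{29}\mathfrak g_n\ne0$ for $n\geq1$, Theorem 5.2(1) is false for $D_4$.

## References

- [BE] G. Benkart, A. Elduque, Cross products, invariants, and centralizers, *J. Algebra* 500 (2018), 69–102.
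- [BSY] R. Burklund, T. Schlank, A. Yuan, The chromatic Nullstellensatz, arXiv:2207.09929.
- [CdM] A. M. Cohen, R. de Man, Computational evidence for Deligne's conjecture regarding exceptional Lie groups, *C. R. Acad. Sci. Paris* 322 (1996), 427–432.
- [CSUW] A. M. Cohen, A. Steinbach, R. Ushirobira, D. Wales, Lie algebras generated by extremal elements, *J. Algebra* 236 (2001), 122–154; arXiv:math/9903077.
- [Cv] P. Cvitanović, *Group Theory: Birdtracks, Lie's, and Exceptional Groups*, Princeton, 2008.
- [D1] P. Deligne, La série exceptionnelle de groupes de Lie, *C. R. Acad. Sci. Paris* 322 (1996), 321–326.
- [D2] P. Deligne, Catégories tensorielles, *Moscow Math. J.* 2 (2002), 227–248.
- [DLZ] P. Deligne, G. I. Lehrer, R. B. Zhang, The first fundamental theorem of invariant theory for the orthosymplectic super group, *Adv. Math.* 327 (2018), 4–24.
- [Di] J. Dixmier, *Enveloping Algebras*, Amer. Math. Soc., 1996.
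- [J] A. Joseph, Kostant's problem, Goldie rank and the Gelfand–Kirillov conjecture, *Invent. Math.* 56 (1980), 191–213.
- [KN] G. Kempf, L. Ness, The length of vectors in representation spaces, *Lecture Notes in Math.* 732 (1979), 233–243.
- [Ku] G. Kuperberg, Spiders for rank 2 Lie algebras, *Comm. Math. Phys.* 180 (1996), 109–151.
- [LM] J. M. Landsberg, L. Manivel, Triality, exceptional Lie algebras and Deligne dimension formulas, *Adv. Math.* 171 (2002), 59–85.
- [LZ] G. I. Lehrer, R. B. Zhang, Polar Brauer categories, infinitesimal braids and Lie superalgebra representations, arXiv:2404.00515.
- [LZ06] G. I. Lehrer, R. B. Zhang, Strongly multiplicity free modules for Lie algebras and quantum groups, *J. Algebra* 306 (2006), 138–174.
- [LZ15] G. I. Lehrer, R. B. Zhang, The Brauer category and invariant theory, *J. Eur. Math. Soc.* 17 (2015), 2311–2351.
- [LZ17] G. I. Lehrer, R. B. Zhang, The first fundamental theorem of invariant theory for the orthosymplectic supergroup, *Comm. Math. Phys.* 349 (2017), 661–702.
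- [LZ21] G. I. Lehrer, R. B. Zhang, The second fundamental theorem of invariant theory for the orthosymplectic supergroup, *Nagoya Math. J.* 242 (2021), 52–76.
- [MST] K. Morrison, N. Snyder, D. P. Thurston, Towards the quantum exceptional series, arXiv:2402.03637.
- [Ra] M. Ramzi, Chromatic Noshift, arXiv:2604.01863.
- [RS] H. Rui, L. Song, Affine Brauer category and parabolic category O in types B, C, D, *Math. Z.* 293 (2019), 503–550.
- [S1] A. Schrijver, Tensor subalgebras and first fundamental theorems in invariant theory, *J. Algebra* 319 (2008), 1305–1319.
- [S2] A. Schrijver, Connection matrices and Lie algebra weight systems for multiloop chord diagrams, arXiv:1412.6932.
- [S3] A. Schrijver, On Lie algebra weight systems for 3-graphs, arXiv:1412.6923.
- [T] D. P. Thurston, The $F_4$ and $E_6$ families have only a finite number of points, preprint, 2004.
- [V] P. Vogel, Algebraic structures on modules of diagrams, *J. Pure Appl. Algebra* 215 (2011), 1292–1339.
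- [W1] B. Westbury, Cubic Jordan algebras are not a series, arXiv:2606.23555.
- [W2] B. Westbury, The exceptional series through the fifth tensor power, arXiv:2607.16353.
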